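\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ah}{\mathcal A}
\newcommand{\Eh}{\mathcal E}
\newcommand{\Hb}{H^\bullet}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\angles}[1]{\left\langle #1\right\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notn}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Formality for hypersurface complements and function fields]{Rational formality for hypersurface complements and function fields}
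\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We decide in which dimensions all complements of complex projective hypersurfaces are formal over $\Q$. They are formal in $\PP^n$ for $n\le 3$, whereas for every $n\ge4$ there is a union of one quadric and four hyperplanes whose complement is not formal. We then determine all complex function fields of transcendence degree at least three whose rational cochain algebra is formal. They are exactly the function fields of smooth projective threefolds with vanishing first Betti number. In particular, on every variety of dimension at least four, all sufficiently small Zariski open subsets fail to be formal. The obstruction is a triple Massey product which is detected by a weighted sum of residues, and which no removal of further divisors can kill.
\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be a smooth connected complex variety, and let $\Ah(U)$ be Sullivan's commutative differential graded algebra (cdga) of rational polynomial forms on $U(\C)$. One calls $U$ \emph{formal} if $\Ah(U)$ is quasi-isomorphic to $\Hb(U,\Q)$. Smooth projective varieties are formal by Deligne--Griffiths--Morgan--Sullivan \cite{DGMS}. Open varieties need not be, but Morgan \cite{Morgan} showed that their rational homotopy type is constrained by mixed Hodge theory.

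For complements of hypersurfaces in $\PP^n$ there is a series of positive results. Complements of hyperplane arrangements are formal by the work of Arnol'd \cite{Arnold} and Brieskorn \cite{Brieskorn}. Kohno \cite{Kohno} proved that every hypersurface complement is $1$-formal. M\u acinic \cite{Macinic} and Cogolludo-Agust\'in--Matei \cite{CM} proved that the complement of every plane curve is formal. Dupont \cite{Dupont} and Cirici--Horel \cite{CH} obtained formality in any dimension under a purity assumption on the cohomology. To the best of our knowledge, it has remained open for each $n\ge3$ whether all hypersurface complements in $\PP^n$ are formal.

The question has a birational counterpart. For a function field $F=\C(X)$, set
\[
\Ah(F):=\varinjlim_U\Ah(U),
\]
where $U$ runs through the nonempty smooth open subsets of $X$, and call $F$ formal if this cdga is. This is the rational analogue of the formality problem for Galois cochains raised by Hopkins and Wickelgren \cite{HW}. With finite coefficients, Merkurjev and Scavia \cite{MS} found obstructions among classes of degree one. By Kohno's theorem, classes of degree one give no rational obstruction on a hypersurface complement.

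In this paper we answer the first question in every dimension, and the second in every dimension at least three.

\subsection{Main results}

Following \cite{Macinic}, we call a map of cdgas a \emph{$k$-quasi-isomorphism} if it is bijective on $H^i$ for $i\le k$ and injective on $H^{k+1}$. We call $U$ \emph{$k$-formal} if a zigzag of such maps joins $\Ah(U)$ to its cohomology. Hypersurfaces may be singular and reducible. Our first result is the following, see Corollary \ref{cor:positive} and Theorem \ref{thm:quadric}.

\begin{theorem}\label{thm:intro-hypersurfaces}
\leavevmode
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For $n\le3$, the complement of every hypersurface in $\PP^n$ is formal.
\item For every $n$, the complement of every hypersurface in $\PP^n$ is $2$-formal.
\item For every $n\ge4$, there is a union of one quadric and four hyperplanes in $\PP^n$ whose complement is not $3$-formal, and hence not formal.
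\end{enumerate}
\end{theorem}

Thus Kohno's theorem can be improved by exactly one degree, and the formality of arrangement complements can be destroyed by a single quadric. One might still hope to restore formality by enlarging the hypersurface. Our main result rules this out, see Theorem \ref{thm:classification}.

\begin{theorem}\label{thm:intro-main}
Let $X$ be a smooth connected projective complex variety of dimension $d\ge3$. The following conditions are equivalent:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item the function field $\C(X)$ is formal,
\item every nonempty open subset of $X$ contains a nonempty formal open subset,
\item $d=3$ and $H^1(X,\Q)=0$.
\end{enumerate}
\end{theorem}

For affine four-space the result is explicit, see Theorem \ref{thm:fourfold}.

\begin{theorem}\label{thm:intro-explicit}
Let $f(s)=s^3-s$, and let $U_0\subset\C^4$ be the complement of the hypersurface
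\[
f(s)\,f(s')\,(s-s')\,\bigl(w^2-f(s)\bigr)\bigl(w'^2-f(s')\bigr)=0 .
\]
Then no nonempty Zariski open subset of $U_0$ is formal.
\end{theorem}

We comment on the lower dimensions. Function fields of curves are formal, since their cohomology lies in degrees at most one. The function field of a smooth projective surface with $H^1=0$ is formal by Corollary \ref{cor:regular}. The function field of $C\times C$ is not formal when $C$ has positive genus, see Example \ref{ex:square}. We do not classify the formal function fields among irregular surfaces.

\subsection{Outline of the proof of Theorem \ref{thm:intro-main}}

Under condition (iii), the source and the target of every higher operation have no simple Hodge structure in common, which gives formality.

For the converse, the difficulty is that the indeterminacy of a Massey product grows with every divisor that is removed. We first treat a surface $S$ fibred over a curve $C$. Suppose that $\kappa=\sum_i\beta_i\gamma_i$ is a divisor class, where $\beta_i\in H^1(S)$ and $\gamma_i\in H^1(C)$. Then $\angles{\beta,\gamma,d\log f}$ is defined at the generic point of $S$ for every $f\in\C(C)^\times$. We add up its residues along all horizontal curves, weighting each curve by a linear function of its cohomology class. Since the residue divisor of a class in $H^1$ is homologically trivial, this sum annihilates the whole indeterminacy. On the product itself it detects $\kappa$.

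On an irregular threefold we then construct a product whose residue along a divisor is of this form. On $\C^4$ we construct one whose residue is the product on an irregular threefold. Noether normalisation carries the last one to all varieties of dimension at least four.

\begin{remark}
Deducing formality from weights is the method of \cite{Morgan,Kohno,Dupont,CH}, and we rely on the functorial form of it due to Cirici and Horel. The closest precedent for our product on surfaces is Bezrukavnikov's result \cite{Bez} that the configuration space of three points on an elliptic curve is not $1$-formal. Products of the shape $\angles{c,a,a}$, as in Section \ref{sec:quadric}, are a classical test for non-semisimple monodromy, see \cite{FGM}. The use of a trace in Lemma \ref{lem:extension} goes back to Taylor \cite{Taylor}.
\end{remark}

\subsection{Content}
Section \ref{sec:criteria} collects criteria for formality and for its failure. Section \ref{sec:positive} contains the positive results. In Section \ref{sec:quadric}, we finish the proof of Theorem \ref{thm:intro-hypersurfaces}. In Section \ref{sec:surfaces}, we compute the Massey product on fibred surfaces. In Section \ref{sec:fields}, we deduce Theorems \ref{thm:intro-main} and \ref{thm:intro-explicit}.

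\section{Criteria for formality and non-formality}\label{sec:criteria}

Varieties are complex, open subsets are Zariski open, and a function field is a finitely generated extension of $\C$. We write $\Hb(F)=\varinjlim_U\Hb(U)$ for the cohomology of a function field $F$.

\subsection{Hodge structures and higher operations}

Let $U$ be smooth, with a smooth compactification $\overline U$. By Deligne \cite[Section 3.2]{Deligne}, the weights of $H^k(U,\Q)$ lie in $[k,2k]$, the graded piece of weight $2k$ is a sum of copies of $\Q(-k)$, and $W_kH^k(U,\Q)$ is the image of $H^k(\overline U,\Q)$. By a \emph{constituent} of a mixed Hodge structure, or of a filtered colimit of them, we mean a simple subquotient.

We need the following functorial version of Morgan's theory \cite[Sections 5--8]{CH}.

\begin{theorem}[Cirici--Horel]\label{thm:CH}
The functor $U\mapsto\Ah(U)$ lifts, as a functor of $\infty$-categories, to commutative algebras in the derived $\infty$-category of rational mixed Hodge structures. The lift induces Deligne's mixed Hodge structure on cohomology.
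\end{theorem}

\begin{lemma}\label{lem:constituents}
Let $\Ah$ be $\Ah(U)$ for a smooth connected variety $U$, or $\Ah(F)$ for a function field $F$, and let $\Hb$ be its cohomology. Suppose that, for all $n\ge3$ and $k_1,\dots,k_n\ge1$, the spaces
\[
H^{k_1}\otimes\dots\otimes H^{k_n}\quad\text{and}\quad H^{k_1+\dots+k_n+2-n}
\]
have no constituent in common. Then $\Ah$ is formal.
\end{lemma}

\begin{proof}
Let $G_0$ be a Levi subgroup of the Tannaka group of rational mixed Hodge structures; it exists by \cite{HM}. The representations of $G_0$ form a semisimple category, and the restriction of a mixed Hodge structure to $G_0$ is the direct sum of its constituents. Non-isomorphic constituents remain simple and non-isomorphic.

Restrict the lift of Theorem \ref{thm:CH} to $G_0$ and, for a function field, pass to the colimit over $U$. In characteristic zero the result is represented by a strict cdga. Hence $\Ah$ is quasi-isomorphic to a cdga of $G_0$-representations. By semisimplicity, this cdga has an equivariant contraction onto $\Hb$ which respects the unit. Homotopy transfer \cite{CG} gives a strictly unital minimal $C_\infty$-model $(\Hb,m_2,m_3,\dots)$ with equivariant operations.

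Let $n\ge3$. The map $m_n$ has degree $2-n$ and vanishes if one input has degree zero. On inputs of positive degree it vanishes by the hypothesis and Schur's lemma.
\end{proof}

\subsection{Massey products}

We use the following case of May's matric Massey products \cite{May}.

\begin{definition}
Let $B$ be a cdga with cohomology $\Hb$. Let $x=(x_i)$ and $y=(y_i)$ be finite families in $H^p$ and $H^q$, indexed by the same set, and let $z\in H^r$. We say that $\angles{x,y,z}$ is \emph{defined} if $\sum_ix_iy_i=0$ and $y_iz=0$ for all $i$. In this case choose representing cocycles, denoted by the same letters, and cochains $u,v_i$ with $du=\sum_ix_iy_i$ and $dv_i=y_iz$. The class of the cocycle
\begin{equation}\label{eq:representative}
uz-(-1)^p\sum_ix_iv_i
\end{equation}
is independent of all choices modulo the \emph{indeterminacy} $\sum_ix_iH^{q+r-1}+H^{p+q-1}z$. We call the product \emph{nonzero} if this class does not lie in the indeterminacy.
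\end{definition}

These products are natural for maps of cdgas, and they vanish when the differential is zero. A nonzero product therefore obstructs formality. If $p,q,r\ge1$ and $p+q+r=5$, it even obstructs $3$-formality. Indeed, the conditions of being defined and of being zero are then equations in $H^{\le4}$ whose unknowns lie in $H^{\le3}$.

\begin{notn}\label{notn:residues}
Except in Section \ref{sec:positive}, cohomology has complex coefficients from now on. We compute Massey products in the smooth de Rham algebra $\Eh(U)$, which is naturally quasi-isomorphic to $\Ah(U)\otimes\C$. A product defined on $U$ is nonzero over $\C(U)$ if and only if it is nonzero on every nonempty open subset of $U$.

For an invertible function $g$, let $[g]\in H^1$ be the class of $\frac1{2\pi i}d\log g$. Let $Y$ be a prime divisor on a smooth variety $X$, and let $t\in\C(X)$ have order one along $Y$. A class $x\in\Hb(\C(X))$ is \emph{regular along $Y$} if it is defined on an open set which meets $Y$. We then write $\bar x\in\Hb(\C(Y))$ for its restriction. The residue map
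\[
\partial_Y\colon H^k(\C(X))\to H^{k-1}(\C(Y))
\]
kills the regular classes. We normalise it so that $\partial_Y[t]=1$ and $\partial_Y(hx)=\partial_Y(h)\,\bar x$ for regular $x$.

For a finite \'etale map $U'\to U$, summation over the fibres defines an $\Eh(U)$-linear chain map $\tr\colon\Eh(U')\to\Eh(U)$. It commutes with base change.
\end{notn}

\begin{lemma}\label{lem:extension}
Let $F\subset F'$ be function fields. A nonzero product $\angles{x,y,z}$ over $F$ remains nonzero over $F'$.
\end{lemma}

\begin{proof}
It suffices to treat a finite extension and a simple transcendental extension. Suppose that the product vanishes on a model $U'$ of $F'$. In the first case we may assume that $U'$ is finite \'etale over a model $U$ of $F$. The trace maps the indeterminacy on $U'$ into the indeterminacy on $U$, and it multiplies \eqref{eq:representative} by the degree. In the second case we may assume that $U'$ is open in $U\times\C$, and we restrict to a slice $U\times\{\mathrm{pt}\}$ which meets $U'$. In both cases the product vanishes over $F$.
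\end{proof}

The next lemma lowers the dimension by one.

\begin{lemma}\label{lem:residue}
Let $X,Y,t$ be as in Notation \ref{notn:residues}. Let $\angles{x,y,z}$ be defined over $\C(X)$, with $z$ regular along $Y$. Assume that one of the following holds for all $i$:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $[t]x_i=0$ and $y_i$ is regular along $Y$; put $x_i'=\partial_Yx_i$ and $y_i'=\bar y_i$;
\item $x_i$ is regular along $Y$ and $[t]y_i=0$; put $x_i'=\bar x_i$ and $y_i'=\partial_Yy_i$.
\end{enumerate}
Then $\angles{x',y',\bar z}$ is defined over $\C(Y)$. If it is nonzero, then so is $\angles{x,y,z}$.
\end{lemma}

\begin{proof}
We may replace $X$ by any open subset which meets $Y$. We can therefore assume that $Y$ is smooth and is the divisor of $t$, that the regular classes are defined on $X$, and that any given finite set of relations in $\Hb(\C(X))$ holds on $U=X\setminus Y$.

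The function $t$ trivialises the normal bundle of $Y$. The boundary of a tubular neighbourhood thus gives a smooth map $j\colon S^1\times Y\to U$. The algebra $\Eh(S^1\times Y)$ is quasi-isomorphic to $\Lambda(\tau)\otimes\Eh(Y)$, where $\tau=j^*[t]$. We have $j^*h=\bar h$ for $h$ defined on $X$. For arbitrary $h\in\Hb(U)$ we have $j^*h=h_0+\tau\,\partial_Yh$ with $h_0\in\Hb(Y)$. If $[t]h=0$, then $\tau h_0=0$, and so $h_0=0$.

Consequently $j^*$ sends $\angles{x,y,z}$ to $\angles{\tau x',y',\bar z}$ in case (a), and to $\angles{x',\tau y',\bar z}$ in case (b). It follows that $\angles{x',y',\bar z}$ is defined. Let $u,v_i$ be cochains for it, let $\omega$ be the resulting cocycle \eqref{eq:representative}, and let $p'$ be the degree of the $x_i'$. On $S^1\times Y$ we use the cochains $-\tau u,v_i$ in case (a), and $(-1)^{p'+1}\tau u,-\tau v_i$ in case (b). They give the cocycle $\pm\tau\omega$.

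If $\angles{x,y,z}$ vanishes over $\C(X)$, we may assume that it vanishes on $U$. Then $\tau\omega$ lies in the indeterminacy on $S^1\times Y$. Taking the coefficient of $\tau$ shows that the class of $\omega$ lies in $\sum_ix_i'\Hb(Y)+\Hb(Y)\bar z$.
\end{proof}

\section{Formality in dimension at most three}\label{sec:positive}

In this section the coefficients are rational.

\begin{theorem}\label{thm:positive}
Let $U$ be a smooth connected affine variety of dimension at most three with $\Pic(U)\otimes\Q=0$. Then $U$ and $\C(U)$ are formal.
\end{theorem}

\begin{proof}
Let $\overline U$ be a smooth projective compactification. The boundary components span $\Pic(\overline U)\otimes\Q$, so this space is finite-dimensional. A nonzero complex abelian variety has infinite rank. Hence $\Pic^0(\overline U)=0$ and $H^1(\overline U)=0$. We claim that $\Hb=\Hb(U)$ has the following properties:
\begin{enumerate}[label=\textnormal{(\arabic*)}]
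\item $H^k=0$ for $k\ge4$,
\item every constituent of $H^1$ is $\Q(-1)$,
\item the constituents of $H^2$ have weight $2$, $3$ or $4$, and none of them is $\Q(-1)$,
\item every constituent of $H^3$ of weight at least $6$ is $\Q(-3)$.
\end{enumerate}
Property (1) holds because $U$ is affine. The others follow from Deligne's results, apart from the last clause of (3). For that clause, recall that $W_2H^2(U)$ is a quotient of the semisimple Hodge structure $H^2(\overline U)$. A constituent $\Q(-1)$ would thus be spanned by the image of a rational class of type $(1,1)$. By the Lefschetz $(1,1)$-theorem such a class comes from $\Pic(\overline U)\otimes\Q$, and so it restricts to zero on $U$.

Every nonempty affine open subset of $U$ satisfies the hypotheses of the theorem. Hence (1)--(4) hold for $\Hb(\C(U))$ as well.

We now apply Lemma \ref{lem:constituents}. Let $n\ge3$. The degree of the target is $2+\sum_i(k_i-1)$, so by (1) there are two cases. If all $k_i$ equal $1$, then the source has weight $2n\ge6$, while the target $H^2$ has weights at most $4$.

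Otherwise one $k_i$ equals $2$, the others equal $1$, and the target is $H^3$. A constituent of the source is then a twist $T(1-n)$ of a constituent $T$ of $H^2$, and its weight is at least $2n\ge6$. By (4), it can occur in $H^3$ only if $n=3$ and $T=\Q(-1)$. This is excluded by (3).
\end{proof}

\begin{corollary}\label{cor:positive}
Let $U$ be the complement of a hypersurface in $\PP^n$. Then $U$ is $2$-formal, and $U$ is formal if $n\le3$.
\end{corollary}

\begin{proof}
The variety $U$ is affine and $\Pic(U)$ is finite, so Theorem \ref{thm:positive} applies for $n\le3$. For $n\ge4$, let $U_3$ be the intersection of $U$ with a general linear subspace of dimension three. By the Lefschetz theorem of Hamm and L\^e \cite{HL}, the pair $(U,U_3)$ is $3$-connected. Hence
\[
\Ah(U)\longrightarrow\Ah(U_3)\simeq\Hb(U_3)\longleftarrow\Hb(U)
\]
is a zigzag of $2$-quasi-isomorphisms.
\end{proof}

\begin{corollary}\label{cor:regular}
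Let $X$ be a smooth connected projective variety of dimension at most three with $H^1(X)=0$. Then $\C(X)$ and all sufficiently small nonempty affine open subsets of $X$ are formal.
\end{corollary}

\begin{proof}
The group $\Pic(X)$ is finitely generated. Theorem \ref{thm:positive} applies to every nonempty affine open subset which avoids a fixed finite set of prime divisors generating it.
\end{proof}

\section{Failure of formality for a quadric and four hyperplanes}\label{sec:quadric}

\begin{theorem}\label{thm:quadric}
Let $g=xy-(z-1)(z-t)$, and let
\[
U=\{(x,y,z,t)\in\C^4: z\,t\,(t-1)\,g\ne0\}.
\]
Then $U\times\C^{n-4}$ is not $3$-formal for any $n\ge4$.
\end{theorem}

Counting the hyperplane at infinity, $U\times\C^{n-4}$ is the complement of one quadric and four hyperplanes in $\PP^n$. The theorem therefore gives part (iii) of Theorem \ref{thm:intro-hypersurfaces}.

\begin{proof}
It suffices to find a nonzero triple product of classes of positive degree in $H^4(U)$. Put
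\[
M=\{(z,t):z\,t\,(t-1)\ne0\},\qquad N=\{(z,t)\in M:z\ne1,\ z\ne t\}.
\]
The divisor $D=\{x=0\}\subset U$ is $\C\times N$. The functions $x,g,z,t$ identify $U'=U\setminus D$ with $\C^\times\times M'$, where $M'=\C^\times\times M$ has coordinates $g,z,t$. Every class in $H^3(U')$ can thus be written uniquely as $[x]\eta+\eta'$, with $\eta\in H^2(M')$ and $\eta'\in H^3(M')$. Its residue along $D$ is $\rho(\eta)$, where
\[
\rho\colon H^2(M')\to H^2(N)
\]
substitutes $[z-1]+[z-t]$ for $[g]$.

We first compute $\rho$. Let $L$ be the span of $[t]$ and $[t-1]$. By \cite{Arnold}, we have
\[
H^2(N)=[z]L\oplus[z-1]L\oplus[z-t]L\cong L^3,
\]
together with the relations $[z-1][z]=0$ and $[z-t][z]=[z-t][t]-[z][t]$. Write a class in $H^2(M')$ as $\eta=e[g][z]+[g]b_1+[z]b_2$, with $e\in\C$ and $b_1,b_2\in L$. Then
\[
\rho(\eta)=[z]\bigl(b_2-e[t]\bigr)+[z-1]\,b_1+[z-t]\bigl(b_1+e[t]\bigr).
\]
Hence $\rho$ is injective, and $\eta_0=[g][z]+[z][t]$ satisfies $\rho(\eta_0)=[z-t][t]$.

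Let $i_*\colon H^k(D)\to H^{k+2}(U)$ be the Gysin map, and set $c=i_*[z-t]\in H^3(U)$ and $a=[t]$. The class $[z-t][t]$ is the residue of $[x]\eta_0$. Hence $ca=i_*([z-t][t])=0$, and $\angles{c,a,a}$ is defined.

The indeterminacy of this product restricts to zero on $U'$. Indeed, $c|_{U'}=0$. A class $h\in H^3(U)$ has no residue along $D$, so $h|_{U'}\in H^3(M')$ by the injectivity of $\rho$. Then $(ha)|_{U'}$ lies in $H^4(M')=0$.

It remains to show that a representative is nonzero on $U'$. Represent $a$ by the form $\frac1{2\pi i}d\log t$, whose square is zero. Choose a closed $3$-form $w$ on $U$ and a form $\theta$ on $U'$ with $d\theta=w$, such that the relative cocycle $(w,\theta)$ represents $[z-t]$ in $H^3(U,U')\cong H^1(D)$. Choose $u$ on $U$ with $du=wa$. Then $ua$ represents $\angles{c,a,a}$.

The relative cocycle $(wa,\theta a)$ represents $[z-t][t]$, and it is cohomologous to $(0,\theta a-u)$. So the closed form $u-\theta a$ on $U'$ has residue $\pm[z-t][t]$. Its class is therefore $\pm[x]\eta_0+\eta'$ for some $\eta'\in H^3(M')$. On $U'$ we have $ua=(u-\theta a)a$, and the class of this form is
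\[
\pm[x]\eta_0[t]=\pm[x][g][z][t]\ne0.\qedhere
\]
\end{proof}

\section{A Massey product on fibred surfaces}\label{sec:surfaces}

The class $c$ of Section \ref{sec:quadric} dies when one more hyperplane is removed. We now construct a product which survives on every nonempty open subset.

\begin{proposition}\label{prop:surface}
Let $\pi\colon S\to C$ be a surjective morphism from a smooth connected projective surface to a smooth projective curve, with connected general fibre $\Gamma$. Let $B\subset H^1(S)$ be a subspace on which the form $(\beta,\beta')\mapsto\int_\Gamma\beta\beta'$ is nondegenerate. Let $\sum_i\beta_i\otimes\gamma_i$ be a nonzero element of $B\otimes H^1(C)$ such that
\[
\kappa=\sum_i\beta_i\,\pi^*\gamma_i\in H^2(S)
\]
is a linear combination of classes of curves. Then, for every nonconstant $f\in\C(C)$, the product $\angles{\beta,\pi^*\gamma,\pi^*[f]}$ is defined and nonzero over $\C(S)$.
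\end{proposition}

\begin{proof}
We omit $\pi^*$ from the notation and put $a=[f]$. The product is defined, since $\kappa$ vanishes on a dense open subset and $H^2(\C(C))=0$. We call an irreducible curve on $S$ \emph{horizontal} if it dominates $C$, and \emph{vertical} otherwise.

For $\beta'\in B$ and $\gamma'\in H^1(C)$, integration along the fibres gives
\[
\int_S\kappa\,\beta'\gamma'=-\sum_i\int_\Gamma\beta_i\beta'\int_C\gamma_i\gamma'.
\]
Both pairings on the right are nondegenerate. We can thus choose $\beta'$ and $\gamma'$ such that the linear form $\lambda(h)=\int_Sh\,\beta'\gamma'$ on $H^2(S)$ satisfies $\lambda(\kappa)\ne0$. Since $\gamma'$ restricts to zero on every vertical curve $D$, we have $\lambda([D])=0$ for such $D$.

Fix a point $P\in C$ with $e=\ord_P(f)\ne0$. For a horizontal curve $D$ with normalisation $\widetilde D$, define
\[
r_D\colon H^1(\C(D))\to\C,\qquad r_D(h)=\frac1{\deg(\widetilde D/C)}\sum_{Q\in\widetilde D,\ Q\mapsto P}\partial_Qh .
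\]
The classes $a$ and $\beta_i$ are regular along $D$. We have $r_D(\bar a)=e$, because the ramification indices above $P$ add up to the degree. We have $r_D(\bar\beta_i)=0$, because $\bar\beta_i$ is defined on all of $\widetilde D$. Now set
\[
\Phi\colon H^2(\C(S))\to\C,\qquad\Phi(\omega)=\sum_{D\text{ horizontal}}\lambda([D])\,r_D(\partial_D\omega).
\]
For each $\omega$ only finitely many terms are nonzero.

We show that $\Phi$ annihilates the indeterminacy. Let $h\in H^1(\C(S))$. For horizontal $D$, the class $\partial_D(h\beta_i)$ is a multiple of $\bar\beta_i$. Hence $\Phi(h\beta_i)=0$. By the localisation sequence, $\sum_D\partial_D(h)[D]=0$ in $H^2(S)$, where $D$ runs through all irreducible curves. As $\lambda$ kills the vertical ones, we obtain
\[
\Phi(ha)=e\sum_{D\text{ horizontal}}\partial_D(h)\,\lambda([D])=e\,\lambda\Bigl(\sum_D\partial_D(h)[D]\Bigr)=0.
\]

Next we evaluate $\Phi$ on a representative. Write $\kappa=\sum_Dn_D[D]$, and let $Z$ be the union of the curves with $n_D\ne0$. Represent the $\beta_i$ and $\gamma_i$ by closed forms on $S$ and $C$. Choose a form $u$ on $S\setminus Z$ with $du=\sum_i\beta_i\gamma_i$, such that the relative cocycle $(\sum_i\beta_i\gamma_i,u)$ represents $\sum_Dn_D[D]$ in $H^2(S,S\setminus Z)$.

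Let $C^\circ\subset C$ be a nonempty affine open subset on which $f$ is invertible, and put $S^\circ=\pi^{-1}(C^\circ)$. Choose forms $v_i$ on $C^\circ$ with $dv_i=\gamma_ia$. The product is represented on $S^\circ\setminus Z$ by
\[
\omega=ua+\sum_i\beta_iv_i .
\]
On the whole of $S^\circ$ we have $\sum_i\beta_i\gamma_ia=-d\bigl(\sum_i\beta_iv_i\bigr)$. The relative cocycle $(\sum_i\beta_i\gamma_ia,ua)$ is therefore cohomologous to $(0,\omega)$. In other words, the boundary of $\omega$ in $H^3(S^\circ,S^\circ\setminus Z)$ is $\bigl(\sum_Dn_D[D]\bigr)a$, up to sign. Applying the Thom isomorphism along a dense open subset of each horizontal $D$, we get $\partial_D\omega=\pm n_D\bar a$, with a sign independent of $D$. Hence
\[
\Phi(\omega)=\pm e\sum_{D\text{ horizontal}}n_D\,\lambda([D])=\pm e\,\lambda(\kappa)\ne0.\qedhere
\]
\end{proof}

\begin{example}\label{ex:square}
Let $C$ be a smooth projective curve of positive genus with a point $o$, and let $\Delta\subset C\times C$ be the diagonal. Then
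\begin{equation}\label{eq:diagonal}
[\Delta]-[C\times o]-[o\times C]=\sum_i\beta_i\otimes\gamma_i
\end{equation}
is a nonzero element of $H^1(C)\otimes H^1(C)$. Proposition \ref{prop:surface} applies to the second projection, with $B$ pulled back from the first factor. Thus $\C(C\times C)$ is not formal.
\end{example}

\section{Failure of formality for function fields}\label{sec:fields}

We first realise the classes $\gamma_i$ as residues of classes on the affine plane.

\begin{notn}\label{notn:c}
Let $C$ be a smooth projective curve, and let $\xi,\eta$ generate $\C(C)$, with $\xi$ nonconstant. The map $(\xi,\eta)$ sends $C$ birationally onto a curve $C_0$ in the plane with coordinates $s,w$. The map $(\xi,\mathrm{id})\colon C\times\C\dashrightarrow\C^2$ is finite \'etale over the complement of finitely many lines $s=\mathrm{const}$. Using its trace, we define, for $\gamma\in H^1(C)$,
\[
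c(\gamma)=\tr\bigl([w-\eta]\,\gamma\bigr)\in H^2(\C(s,w)).
\]
\end{notn}

\begin{lemma}\label{lem:c}
We have $\partial_{C_0}c(\gamma)=\gamma$, and $[g]\,c(\gamma)=0$ for every $g\in\C(s,w)^\times$.
\end{lemma}

\begin{proof}
The covering is \'etale over the generic point of $C_0$. The residue of a trace is therefore the sum of the traces of the residues along the curves above $C_0$. The class $[w-\eta]\gamma$ is regular along all these curves except the graph $w=\eta$. There its residue is $\gamma$, and the graph maps birationally to $C_0$. The second assertion holds because an affine surface has no cohomology in degree three.
\end{proof}

\begin{proposition}\label{prop:threefold}
Let $X$ be a smooth connected projective threefold, and let $\phi\colon X\to\PP^2$ be a morphism. Assume that $\phi$ is smooth with connected fibres $\Gamma$ over an open subset $V\subset\C^2$ which meets $C_0$, and that $(\beta,\beta')\mapsto\int_\Gamma\beta\beta'$ is nondegenerate on $H^1(X)$. Let
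\[
\kappa=\sum_i\beta_i\otimes\gamma_i\in H^1(X,\Q)\otimes H^1(C,\Q)
\]
be a nonzero class of type $(1,1)$. Then $\angles{\beta,\phi^*c(\gamma),\phi^*[s]}$ is defined and nonzero over $\C(X)$.
\end{proposition}

\begin{proof}
By the Lefschetz $(1,1)$-theorem, $\kappa$ is a rational multiple of the Chern class of a line bundle on $X\times C$. Pulling back the covering of Notation \ref{notn:c} along $\phi$ gives a finite \'etale covering $X'\subset X\times C$ of a dense open subset of $X$. The projection formula yields
\[
\sum_i\beta_i\,\phi^*c(\gamma_i)=-\tr\bigl([w\circ\phi-\eta]\;\kappa|_{X'}\bigr).
\]
A line bundle is trivial on a dense open subset of $X'$, so this class vanishes over $\C(X)$. Together with Lemma \ref{lem:c}, this shows that the product is defined.

Let $Y$ be the closure of $\phi^{-1}(C_0\cap V)$. It is irreducible, since the fibres over $V$ are smooth and connected. Let $t$ be the pullback of a reduced equation of $C_0$. It has order one along $Y$, since $\phi$ is smooth over $V$. The classes $\beta_i$ and $\phi^*[s]$ are regular along $Y$. By Lemma \ref{lem:c}, we have $[t]\,\phi^*c(\gamma_i)=0$, and $\partial_Y\phi^*c(\gamma_i)$ is the pullback of $\gamma_i$.

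Choose a smooth projective model $S\to Y$ on which $\phi$ induces a morphism $\pi\colon S\to C$. By case (b) of Lemma \ref{lem:residue}, it suffices to show that $\angles{\beta,\pi^*\gamma,\pi^*[\xi]}$ is nonzero over $\C(S)$. The general fibre of $\pi$ is a fibre $\Gamma$ of $\phi$. The nondegeneracy assumption thus shows that $H^1(X)$ injects into $H^1(S)$. We conclude by Proposition \ref{prop:surface}, with $B$ the image of $H^1(X)$ and $f=\xi$.
\end{proof}

\begin{corollary}\label{cor:irregular}
Let $X$ be a smooth connected projective threefold with $H^1(X)\ne0$. Then there is a nonzero product $\angles{x,y,z}$ over $\C(X)$.
\end{corollary}

\begin{proof}
Embed $X$ in a projective space and project from a general linear subspace of codimension three. Blowing up the finitely many base points does not change $H^1(X)$ and gives a morphism $\phi$ to $\PP^2$. Over a dense open subset $V\subset\C^2$, this morphism is smooth and its fibres $\Gamma$ are connected linear sections of $X$. By the hard Lefschetz theorem, the form $\int_\Gamma\beta\beta'$ is nondegenerate on $H^1(X,\Q)$. Its inverse is a nonzero rational tensor of type $(1,1)$ in $H^1(X)\otimes H^1(X)$.

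Let $C$ be a copy of one of the curves $\Gamma$. Restriction $H^1(X)\to H^1(C)$ is injective, so the image $\kappa$ of this tensor in $H^1(X)\otimes H^1(C)$ is nonzero. Choose $\xi,\eta$ as in Notation \ref{notn:c}. After adding constants to them, $C_0$ meets $V$. Now Proposition \ref{prop:threefold} applies.
\end{proof}

Applying the construction of Notation \ref{notn:c} to the classes $\beta_i$ as well, we remove the need for irregularity at the cost of one more dimension.

\begin{theorem}\label{thm:fourfold}
The variety $U_0\subset\C^4$ of Theorem \ref{thm:intro-explicit} carries a product $\angles{x,y,z}$ which is nonzero over $\C(U_0)$. In particular, no nonempty open subset of $U_0$ is formal.
\end{theorem}

\begin{proof}
Let $C$ be the elliptic curve $\eta^2=f(\xi)$, where $f(s)=s^3-s$, and let $o$ be its point at infinity. Let $\kappa=\sum_i\beta_i\otimes\gamma_i$ be the class \eqref{eq:diagonal}. The classes $c(\gamma)$ are defined on the affine surface $W=\{f(s)(w^2-f(s))\ne0\}$, and $U_0$ is the open subset $s'\ne s$ of $W\times W$. We use the coordinates $s',w'$ on the first factor and $s,w$ on the second. Let $x_i$ be the pullback of $c(\beta_i)$ from the first factor, let $y_i$ be the pullback of $c(\gamma_i)$ from the second, and let $z=[s]$.

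We have $y_iz=0$, since $H^3(W)=0$. The product of the two double coverings is a finite \'etale covering $U_1\to U_0$ with $U_1\subset(C\times\C)^2$, and
\[
\sum_ix_iy_i=-\tr\bigl([w'-\eta']\,[w-\eta]\;\kappa|_{U_1}\bigr).
\]
The image of $U_1$ in $C\times C$ avoids $\Delta$, $C\times o$ and $o\times C$. Hence $\kappa|_{U_1}=0$, and $\angles{x,y,z}$ is defined on $U_0$.

Let $Y=C_0\times\C^2\subset\C^4$ be the divisor of $t=w'^2-f(s')$. The classes $y_i$ and $z$ are regular along $Y$. By Lemma \ref{lem:c}, we have $[t]x_i=0$ and $\partial_Yx_i=\beta_i$. Case (a) of Lemma \ref{lem:residue} reduces us to showing that $\angles{\beta,c(\gamma),[s]}$ is nonzero over $\C(C\times\PP^2)$. This is Proposition \ref{prop:threefold} for the projection $C\times\PP^2\to\PP^2$.
\end{proof}

We can now assemble the classification.

\begin{theorem}\label{thm:classification}
Let $X$ be a smooth connected projective variety of dimension $d\ge3$. If $d=3$ and $H^1(X)=0$, then $\C(X)$ and all sufficiently small nonempty affine open subsets of $X$ are formal. In all other cases, neither $\C(X)$ nor any sufficiently small nonempty open subset of $X$ is formal.
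\end{theorem}

\begin{proof}
The first assertion is contained in Corollary \ref{cor:regular}. In the other cases there is a nonzero product $\angles{x,y,z}$ over $\C(X)$. For $d=3$ this is Corollary \ref{cor:irregular}. For $d\ge4$, the field $\C(X)$ contains a rational function field in four variables, and we apply Theorem \ref{thm:fourfold} and Lemma \ref{lem:extension}.

The product is defined on some nonempty open subset $U\subset X$, and it is nonzero on every nonempty open subset of $U$. Hence neither $\C(X)$ nor any of these open subsets is formal over $\C$, and so none of them is formal over $\Q$.
\end{proof}

\end{document}
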